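\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CE}{\mathcal E}
\newcommand{\CL}{\mathcal L}
\newcommand{\CG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\supp}{supp}

\title{Quenched Fluctuations of the Anharmonic Crystal\\ on Random Planar Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

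\begin{document}
\maketitle

\begin{abstract}
We consider the Ginzburg--Landau $\nabla\phi$ interface model, with an even and
uniformly convex potential $V\in C^2(\R)$, on the mated-CRT map of parameter
$\gamma\in(0,2)$ with the disk topology. We prove that under the Tutte embedding,
and conditionally on the map, the height converges to a Gaussian free field. Its
stiffness is a deterministic constant, so the limit is independent of the Liouville
quantum gravity surface to which the map converges. This settles, for this family of
interacting fields and maps, the quenched universality conjecture formulated by Holden
and Sun. The proof goes through a central limit theorem for the model in planar
environments which are ergodic only modulo scaling.
\end{abstract}

\section{Introduction}

This article concerns the Ginzburg--Landau $\nabla\phi$ interface (GL) model, or
anharmonic crystal, when the underlying lattice is a random planar map. By a
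\emph{Dirichlet graph} we mean a finite graph $G$ with distinguished boundary vertices,
at least one in each component. The other vertices are interior, and functions on $G$
vanish on the boundary. The GL model on $G$ with source $f$ is the probability measure
\[
 \mu_{G,f}(d\phi)\propto
 \exp\Big(-\sum_e V(\nabla\phi(e))+\la f,\phi\ra\Big)\prod_{x\text{ interior}}d\phi(x),
 \qquad \la f,\phi\ra=\sum_x f(x)\phi(x).
\]
We write $\mu_G=\mu_{G,0}$. The potential $V\in C^2(\R)$ is fixed throughout, and
\begin{enumerate}
\item $V$ is even,
\item $0<\lambda\le V''\le\Lambda<\infty$.
\end{enumerate}

On $\Z^2$ the scaling limit is the Gaussian free field (GFF). In infinite volume this is
due to Naddaf and Spencer \cite{NS97} and to Giacomin, Olla and Spohn \cite{GOS01}, for
the Gibbs states of Funaki and Spohn \cite{FS97}. Bounded domains were treated by Miller
\cite{Mil11}. Later work has made the theory quantitative \cite{AW22} and has reached
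classes of non-convex potentials \cite{BS11,BCS26}. All of it takes place on a
translation invariant lattice.

A model with a conformally invariant limit on a regular lattice is expected to have the
same limit on a conformally embedded random planar map. The convergence should be
\emph{quenched}, that is, it should hold conditionally on the map, and it should not
matter whether the law of the map is weighted by the model. This conjecture is stated by
Holden and Sun \cite{HS23} and in the survey \cite{GHS23}. It is known for random walk on
mated-CRT maps, by Gwynne, Miller and Sheffield \cite{GMS21,GMS22} and Berestycki and
Gwynne \cite{BG22}, and on tree-weighted maps, by Holden \cite{Hol26} (see also
\cite{HY26}). It is also known for site percolation on uniform triangulations
\cite{HS23}. When $V$ is quadratic, the GL model is Gaussian and is governed by the
Green's function of the walk, so it is close to the scope of \cite{GMS21,BG22}. To our
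knowledge, no quenched scaling limit on a random planar map was known for any
non-quadratic $V$.

Two difficulties separate this case from the earlier ones. The first is that the map has
no microscopic length scale. The sizes of its faces range over different powers of the
number of vertices, and the degrees are unbounded. Moreover, the vertices which carry the
Dirichlet energy of a smooth function are typical for Lebesgue measure, and they form a
vanishing fraction of all vertices. The second is that the coefficients to be homogenized
are not a function of the map. They are given by $V''(\nabla\phi)$, so they depend on the
field, on time and on the boundary condition.

\subsection{Main Results}

We recall the mated-CRT map with the disk topology \cite{GMS21}. Fix $\gamma\in(0,2)$.
Let $(L,R)$ be a planar Brownian motion with correlation $-\cos(\pi\gamma^2/4)$,
conditioned to travel from $(0,0)$ to $(1,0)$ inside the positive quadrant in time $1$.
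Times $s\le t$ are \emph{identified} if $X_s=X_t=\inf_{[s,t]}X$ for $X=L$ or $X=R$. The
map $\CG_n$ has a vertex $x\in\{1/n,\dots,1\}$ for each interval $[x-1/n,x]$, and two
vertices are adjacent if their intervals contain identified times. A vertex is on the
boundary if its interval contains a time $t$ with $L_t=\inf_{[t,1]}L$. Non-consecutive
vertices which are adjacent through both $L$ and $R$ are joined by a double edge. It may
be counted once or twice below; only the constant $\beta$ depends on the choice.

By mating of trees \cite{DMS21,AG21}, $(L,R)$ encodes a $\gamma$-Liouville quantum gravity
disk $(\D,h)$ together with a space-filling $\mathrm{SLE}_{16/\gamma^2}$ loop $\eta$, which
is parameterized by the area measure $\mu_h$. The vertex $x$ corresponds to the cell
$\eta([x-1/n,x])$. Let $\Psi_n$ be the Tutte embedding of $\CG_n$, centered at a uniform
vertex, and embed $(\D,h)$ with the matching normalization as in \cite{GMS21}. Then
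$n^{-1}\sum_x\delta_{\Psi_n(x)}\to\mu_h$. For a positive definite matrix $A$, the
\emph{$A$-GFF} on a domain $D$ is the centered Gaussian field with covariance
$(-\nabla\cdot A\nabla)^{-1}$ and zero boundary values.

\begin{theorem}[Central Limit Theorem]\label{thm:disk}
There is a deterministic constant $\beta=\beta(\gamma,V)\in(0,\infty)$ with the following
property. Given $(h,\eta)$, let $\phi_n$ have law $\mu_{\CG_n}$ and let $\Phi$ be a
$\beta I$-GFF on $\D$. For all $F_1,\dots,F_k\in C_c(\D)$, the conditional law of
\[
 \Big(\frac1n\sum_{x\in\CG_n}F_i(\Psi_n(x))\,\phi_n(x)\Big)_{i\le k}
\]
given $(h,\eta)$ converges in probability to the conditional law of
$(\la\Phi,F_i\mu_h\ra)_{i\le k}$. Moreover, if $\phi_n$ is viewed as a function which is
constant on each cell, then its conditional law converges in probability to the law of
$\Phi$ in $H^{-s}_{\rm loc}(\D)$, for every $s>0$.
\end{theorem}

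In particular, $(h,\eta,\phi_n)$ converges in law to $(h,\eta,\Phi)$ with $\Phi$
independent of $(h,\eta)$. The heights are not rescaled, and $V$ is not assumed to be
close to a quadratic. We make no claim about uniform or tree-weighted maps.

The theorem comes from a result about general environments, in the framework of
\cite{GMS22}. A \emph{cell configuration} $\CH$ on $\C$ or $\ol\D$ is a locally finite
cover by compact connected sets with non-empty interiors, the \emph{cells}, any two of
which have a Lebesgue null intersection. It carries a locally finite graph structure in
which adjacent cells intersect. We write $|H|$, $d(H)$, $\deg(H)$ and $x_H$ for the area,
diameter, degree and centroid of a cell, and $H_z$ for the cell containing $z$. A function
on cells is identified with the function $z\mapsto u(H_z)$. An important example is
\[
 w(H)=\deg(H)\,d(H)^2/|H|.
\]
We make the following assumptions on a random cell configuration $\CH$ on $\C$. Here $B_R$
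is the disk of radius $R$ centered at $0$.
\begin{enumerate}
\item[(A1)] $\CH$ is \emph{ergodic modulo scaling}. That is, events invariant under
translations and dilations are trivial, and
$\EE\int F(\CH,0,z)\,dz=\EE\int F(\CH,z,0)\,dz$ for every measurable $F\ge0$ which is
invariant under translations and is multiplied by $r^{-2}$ under dilation by $r$.
\item[(A2)] The cells meeting any horizontal or vertical segment span a connected
subgraph.
\item[(A3)] $\EE\,w(H_0)^p<\infty$ for all $p<\infty$.
\item[(A4)] There is a constant $\sigma>0$ such that almost surely, for all large $R$,
every cell meeting $B_R$ satisfies $R^{-1/\sigma}\le d(H)\le R^{1-\sigma}$.
\end{enumerate}

\begin{theorem}\label{thm:general}
Assume {\rm(A1)--(A4)}. There is a deterministic positive definite matrix $A$ such that
the following holds for almost every $\CH$. Let $D$ be a bounded Lipschitz domain. Then the
GL model on the cells of $\eps\CH$ contained in $D$, with height zero on all other cells,
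converges in law as $\eps\to0$ to the $A$-GFF on $D$, in $H^{-s}_{\rm loc}(D)$ for every
$s>0$.
\end{theorem}

Both theorems follow from a local statement about the mean height
$m_{G,f}=\int\phi\,d\mu_{G,f}$. Put
\[
 \CE(v)=\sum_e|\nabla v(e)|^2,\qquad \|f\|_G=\sup\{\la f,v\ra:\CE(v)\le1\}.
\]
Let $K$ be compact. A Dirichlet graph $G$ \emph{extends $\CH$ over $K$} if the cells
meeting $K$ and their neighbors are interior vertices of $G$, and each cell meeting $K$ has
the same edges in $G$ as in $\CH$. Such a graph is arbitrary away from $K$. The pair
$(G,f)$ is \emph{$(K,M)$-admissible} if $G$ extends $\CH$ over $K$ and
\begin{equation}\label{eq:adm}
 |f(H)|\le M|H|\ \text{ if }H\cap K\ne\emptyset,\qquad \|f\|_G\le M,\qquad
 \int_Kv^2\le M\CE(v)\ \text{ for all }v.
\end{equation}
For a smooth $\psi$ supported in the interior of $K$, let
\[
 \Delta(\CH;\psi,K,M)=\sup_{(G,f)}\Big|\sum_{H\cap K\neq\emptyset}f(H)\psi(x_H)
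 +\int m_{G,f}\,\nabla\cdot A\nabla\psi\Big|,
\]
where the supremum is over $(K,M)$-admissible pairs. A sequence $(\CH_n)$ is
\emph{$A$-homogenizing} on an open set $U$ if $\Delta(\CH_n;\psi,K,M)\to0$ for all compact
$K\subset U$ and all $\psi$ and $M$.

\begin{theorem}[Harmonicity of the Mean]\label{thm:mean}
Assume {\rm(A1)--(A4)}. There is a deterministic positive definite matrix $A$ such that
almost surely $(\eps\CH)_{\eps\to0}$ is $A$-homogenizing on $\C$.
\end{theorem}

The homogenizing property is local, by a partition of unity. It is also conformally
invariant when $A$ is scalar. This is what lets us carry it from one random surface to
another.

Our proof uses the dynamic coupling of Funaki and Spohn \cite{FS97}. Stationary couplings
were combined with the Caccioppoli inequality by Miller \cite{Mil11}, who also proved the
approximate harmonicity of the mean on $\Z^2$. Lemma~\ref{lem:coupling} is a form of his
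energy bound. The averaging over lines and the basic ergodic theorem are from \cite{GMS22}.
The test function in Section~\ref{sec:mean} is Tartar's \cite{Tar09}, and the treatment of
the time derivative in Lemma~\ref{lem:corrector} is in the spirit of \cite{LOY98}. We use
neither Nash's estimates nor bounds on heat kernels.

\subsection{Outline}

Section~\ref{sec:cells} sets up the calculus on cell configurations, and
Section~\ref{sec:gl} recalls the Langevin dynamics. In Section~\ref{sec:dyn} we construct
an infinite volume gradient field which is covariant under dilations, and we show that it
approximates every finite volume model on most of the area. Section~\ref{sec:corr}
constructs the correctors and the matrix $A$. Theorem~\ref{thm:mean} is proved in
Section~\ref{sec:mean}, and Theorems~\ref{thm:disk} and~\ref{thm:general} in
Section~\ref{sec:clt}. The appendices contain Poincar\'e inequalities, the ergodic theorem,
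and estimates for SLE cells.

\section{Cell Configurations}\label{sec:cells}

\subsection{Notation}

Squares are closed and axis-parallel, $cS$ is the concentric dilation of a square $S$, and
$u_S$ is the average of $u$ over $S$. For an oriented edge $e=(e_-,e_+)$ put
\[
 \nabla u(e)=u(e_+)-u(e_-),\qquad \ol u(e)=\tfrac12\big(u(e_+)+u(e_-)\big),
\]
so that $\nabla(uv)=\ol u\nabla v+\ol v\nabla u$. For an antisymmetric function $\theta$ on
oriented edges, let $\nabla^*\theta(x)=\sum_{e_+=x}\theta(e)$. An unrestricted sum over $e$
counts each edge once, so $\sum_e\theta\nabla u=\la\nabla^*\theta,u\ra$.

A continuous function on $\C$ is evaluated on a cell at its centroid. This applies in
particular to the coordinates $x_1,x_2$. Put $d(e)=d(e_-)+d(e_+)$, so that
$|\nabla x_i(e)|\le d(e)$, and fix a point $z_e\in e_-\cap e_+$. Let $E(S)$ be the set of
edges whose two endpoints meet $S$, and let $\CE_S(u)=\sum_{E(S)}|\nabla u|^2$.

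A sequence $(\CH_n)$ is \emph{regular} on a connected open set $U$ if the following hold.
\begin{enumerate}
\item[(R1)] For each compact $K\subset U$, the largest diameter $\rho_n(K)$ of a cell
meeting $K$ tends to $0$. For some $N=N(K)$ and all large $n$, the smallest diameter is at
least $\rho_n(K)^N$.
\item[(R2)] For each $p\ge1$ there is a $C_p$ with $\limsup_n\int_Sw^p\le C_p|S|$ for all
squares $S\subset U$.
\item[(R3)] The cells meeting a horizontal or vertical segment in $U$ span a connected
subgraph.
\end{enumerate}
For a regular sequence, a square $S$ of side $\ell\ge\rho_n(K)$ with $3S$ in a fixed compact
subset of $U$, and large $n$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:frost}
 \sum_{e\in E(S\cap K)}d(e)^2\le2\int_{3S}w\le C\ell .
\end{equation}
The other properties of regular sequences that we need are in Appendix~\ref{app:poincare}.

\subsection{Covariant Fields}

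From here to the end of Section~\ref{sec:mean}, $\CH$ satisfies (A1)--(A4). The next lemma
is proved in Appendix~\ref{app:erg}.

\begin{lemma}\label{lem:erg}
Let $F(\CH)$ be integrable and invariant under dilations. Almost surely, for every square
$S$, we have $\int_SF(\eps\CH-z)\,dz\to|S|\,\EE F$ as $\eps\to0$.
\end{lemma}

Together with (A2)--(A4), this shows that $(\eps\CH)$ is almost surely regular on $\C$. The
constants $C_p=\EE w(H_0)^p$ and $N$ are deterministic.

Attach to the cells independent two-sided Brownian motions $W=(W_H)$. We write $\E$ for
expectation over Brownian motions, with $\CH$ fixed, and $T_t$ for the time shift of their
increments. A \emph{field of degree $k$} is a measurable function of $(\CH,W)$ and of a cell
or an oriented edge. It must be unchanged by translations, and be multiplied by $r^k$ when
$\CH$ is dilated by $r$, with $W$ carried along unchanged.

If $F(H,H')\ge0$ is a function of two cells which has degree $2$ in this sense, then (A1),
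applied to $\E F(H_z,H_{z'})/(|H_z||H_{z'}|)$, gives
\begin{equation}\label{eq:mt}
 \EE\,\frac1{|H_0|}\sum_H\E F(H_0,H)=\EE\,\frac1{|H_0|}\sum_H\E F(H,H_0).
\end{equation}
In particular, an invariant property which holds almost surely at $H_0$ holds almost surely
at every cell.

Let $\CL_0$ and $\CL_1$ be the real Hilbert spaces of degree $1$ fields, on cells and
antisymmetric on edges respectively, with norms
\[
 \|g\|^2=\EE\,\frac{\deg(H_0)}{|H_0|}\,\E g(H_0)^2,\qquad
 \|\theta\|^2=\EE\,\frac1{2|H_0|}\sum_{e_-=H_0}\E\theta(e)^2 .
\]
By \eqref{eq:mt}, the operator $\nabla:\CL_0\to\CL_1$ is bounded, with adjoint
$\nabla^\dagger=\deg^{-1}\nabla^*$. By \eqref{eq:mt} and (A3), every antisymmetric degree
$1$ field with $\E\theta(e)^2\le Cd(e)^2$ lies in $\CL_1$. An example is $\nabla x_i$. The
shifts $T_t$ form a strongly continuous orthogonal group on each space, and they commute
with $\nabla$ and $\nabla^\dagger$. We denote the skew-adjoint generator by $\partial$.

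Let $\theta,\theta'\in\CL_1$, evaluated on $\eps\CH$. By Lemma~\ref{lem:erg}, almost surely,
\begin{equation}\label{eq:erg}
 \sum_{z_e\in S}\ol\zeta(e)\,\E[\theta(e)\theta'(e)]\longrightarrow
 \la\theta,\theta'\ra\int_S\zeta
\end{equation}
for all squares $S$ and all continuous $\zeta$. Likewise, for $g\in\CL_0$, the sums
$\sum_{H\cap S\ne\emptyset}\deg(H)\E g(H)^2$ stay bounded. We will use these facts for
countably many fields only.

\section{The Ginzburg--Landau Model}\label{sec:gl}

Under $\mu_G$ the field is centered, since $V$ is even. The Brascamp--Lieb inequality
\cite{BL76} states that
\begin{equation}\label{eq:bl}
 \int\la f,\phi\ra^2\,d\mu_G\le\lambda^{-1}\|f\|_G^2 .
\end{equation}
In particular, each $\nabla\phi(e)$ has second moment at most $1/\lambda$.

We run the Langevin dynamics with speed measure $\deg$. At each interior vertex,
\[
 \deg(x)\,d\phi_t(x)=\big(f-\nabla^*V'(\nabla\phi_t)\big)(x)\,dt
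 +\sqrt{2\deg(x)}\,dW_x(t).
\]
This equation makes no reference to an embedding. It is reversible for $\mu_{G,f}$, and its
drift is Lipschitz and strongly monotone in $\ell^2(\deg)$. Hence two solutions with the
same noise approach each other exponentially fast. Sending the initial time to $-\infty$
gives a stationary solution $\phi_t=\phi^{G,f}\circ T_t$, where $\phi^{G,f}$ is a function of
the noise and has law $\mu_{G,f}$. We write $\phi^G=\phi^{G,0}$.

Let $u=\phi^{G,f}-\phi^{G'}$. Suppose that $x$ has the same edges and the same Brownian
motion in $G$ and in $G'$. Then $u(x)$ is continuously differentiable in time, its
derivative $\partial u(x)$ is square integrable, and at $x$ we have
\begin{equation}\label{eq:lin}
 \deg\cdot\,\partial u+\nabla^*(b\nabla u)=f,\qquad
 b=\int_0^1V''(\nabla\phi^{G'}+s\nabla u)\,ds\in[\lambda,\Lambda].
\end{equation}
When $G'=G$, multiply by $u$, sum, and use stationarity. This gives
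$\lambda\E\CE(u)\le\E\la f,u\ra$, and therefore
\begin{equation}\label{eq:energy}
 \E\,\CE(u)\le\lambda^{-2}\|f\|_G^2,\qquad \E u=m_{G,f}.
\end{equation}

\section{Dynamics}\label{sec:dyn}

In Sections~\ref{sec:dyn}--\ref{sec:mean} we fix a square $Q$. We put $K=12Q$ and let $\rho$
be the largest diameter of a cell of $\eps\CH$ meeting $13Q$. Estimates hold for almost
every $\CH$ and all small $\eps$. Constants may depend on $\CH$ and $Q$, but not on $\eps$ or
on the Dirichlet graphs involved. If $G$ extends $\eps\CH$ over $K$, then its vertices which
are cells are driven by $W$, and the others by additional independent Brownian motions.

\subsection{Coupling Bound}

\begin{lemma}\label{lem:coupling}
Let $\delta>0$. If $G$ and $G'$ extend $\eps\CH$ over $K$, then
$\E\,\CE_{2Q}(\phi^G-\phi^{G'})\le C_\delta\rho^{-\delta}$.
\end{lemma}

\begin{proof}
Let $u=\phi^G-\phi^{G'}$ on the cells meeting $K$. Take a Lipschitz function $\chi$ which
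equals $1$ on $\frac52Q$ and vanishes outside $3Q$. Put
\[
 c=\frac{\sum\deg\cdot\,\chi^2u}{\sum\deg\cdot\,\chi^2},\qquad v=u-c .
\]
Since $\sum\deg\cdot\,\chi^2v=0$, the time derivative of $\sum\deg\cdot\,\chi^2v^2$ equals
$2\sum\deg\cdot\,\chi^2v\,\partial u$. Its mean is zero by stationarity. So \eqref{eq:lin}
gives $\E\sum_eb\,\nabla v\,\nabla(\chi^2v)=0$. We now use the identity
\[
 \nabla v\,\nabla(\chi^2v)=|\nabla(\chi v)|^2-v(e_-)v(e_+)|\nabla\chi|^2
\]
and the bound $\sum_e|\nabla\chi|^2\le C$ from \eqref{eq:frost}. They give
\[
 \E\,\CE_{2Q}(u)\le C\max_{H\cap4Q\ne\emptyset}\E v(H)^2 .
\]
Each $v(H)$ is a convex combination of differences $u(H)-u(H')$ between cells meeting $4Q$.
By Lemma~\ref{lem:poincare}(ii), the functional $\phi\mapsto\phi(H)-\phi(H')$ has norm at
most $C_\delta\rho^{-\delta/2}$ on each of $G$ and $G'$. Apply \eqref{eq:bl} to $\phi^G$ and
to $\phi^{G'}$.
\end{proof}

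The bound does not tend to zero. It is useful because each cell has area at most $\rho^2$, so
the edges on which the two gradients differ appreciably occupy very little area.

\subsection{A Covariant Gradient Field}

A single exhaustion of the plane would single out an origin and a scale. We avoid this by
averaging over both.

\begin{proposition}\label{prop:xi}
There is an antisymmetric edge field $\xi$ of degree $0$ such that, almost surely,
$\E\xi(e)^2\le1/\lambda$ for all $e$, and the following holds for every $Q$ and $\delta>0$.
If $G$ extends $\eps\CH$ over $K$, then
\begin{equation}\label{eq:xi}
 \E\sum_{e\in E(2Q)}|\nabla\phi^G(e)-\xi(e)|^2\le C_\delta\rho^{-\delta}.
\end{equation}
\end{proposition}

\begin{proof}
For $z\in\C$ and $r>0$, let $\phi^{z,r}$ be the stationary solution whose interior vertices
are the cells meeting $B_{2r}(z)$, extended by zero. For an edge $e$, let $\pi_k^e$ be the
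following law of $(z,r)$. The variable $\log(r/d(e))$ is uniform on $[k,2k]$. Given $r$, the
point $z$ is uniform in the disk of radius $r$ about $\frac12(x_{e_-}+x_{e_+})$. Define
\[
 \xi_k(e)=\int\nabla\phi^{z,r}(e)\,d\pi_k^e(z,r).
\]
This is an antisymmetric field of degree $0$, and $\E\xi_k(e)^2\le1/\lambda$ by \eqref{eq:bl}.
Hence the fields $d(\cdot)\xi_k$ are bounded in $\CL_1$. By Mazur's lemma there are convex
combinations $\tilde\xi_j$ of $\{\xi_k:k\ge j\}$ such that $d(\cdot)\tilde\xi_j$ converges in
$\CL_1$. Call the limit $d(\cdot)\xi$. Along a subsequence, for almost every $\CH$, we have
$\E|\tilde\xi_j(e)-\xi(e)|^2\to0$ at every edge.

Now fix $\CH$, $\eps$ and an edge $e_0$. For each $e$, the total variation distance between
$\pi_k^e$ and $\pi_k^{e_0}$ tends to zero. So $\xi_k(e)$ differs by $o(1)$, in $L^2(\E)$,
from
\[
 \xi_k'(e)=\int\nabla\phi^{z,r}(e)\,d\pi_k^{e_0}(z,r).
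\]
For large $k$, all the graphs in this integral extend $\eps\CH$ over $K$. By
Lemma~\ref{lem:coupling} and convexity, \eqref{eq:xi} holds with $\xi_k'$ in place of $\xi$.
The sum has finitely many terms, so the bound passes to the convex combinations and to their
limit.
\end{proof}

Define $a=V''(\xi)$. This is a symmetric edge field of degree $0$ with values in
$[\lambda,\Lambda]$, and it acts on $\CL_1$ by multiplication.

\begin{lemma}[Change of Environment]\label{lem:env}
Let $\theta\in\CL_1$. Let $b$ be as in \eqref{eq:lin}, with $G'=G$. Almost surely, uniformly
over $(K,M)$-admissible pairs $(G,f)$,
\[
 \E\sum_{z_e\in Q}(b-a)^2\theta^2\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Let $\tau,T>0$. Since $V''$ is uniformly continuous on compact sets,
\[
 (b-a)^2\le\tau+\Lambda^2T^{-2}\xi^2
 +C_{\tau,T}\big(|\nabla\phi^G-\xi|^2+|\nabla u|^2\big).
\]
Fix an integer $L$, and recall that $d(e)\le2\rho$. By \eqref{eq:frost}, \eqref{eq:energy}
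and \eqref{eq:xi} with $\delta=1$, the terms with $|\theta(e)|\le Ld(e)$ contribute at most
\[
 CL^2\big(\tau+T^{-2}+C_{\tau,T}\,\rho^2(\rho^{-1}+M^2)\big).
\]
By \eqref{eq:erg}, the other terms contribute at most
$\Lambda^2|Q|\,\|\theta\one_{\{|\theta|>Ld\}}\|^2+o(1)$. Let $\eps\to0$, then $\tau\to0$ and
$T\to\infty$, and finally $L\to\infty$.
\end{proof}

\section{Correctors}\label{sec:corr}

\subsection{The Homogenized Matrix}

Call $(g,J)\in\CL_0\times\CL_1$ a \emph{conservative pair} if $g\in\Dom\partial$ and
$\partial g=\nabla^\dagger J$. Such pairs form a vector space, and each of them satisfies
\begin{equation}\label{eq:orth}
 \la J,\nabla g\ra=\la\partial g,g\ra=0 .
\end{equation}

\begin{lemma}\label{lem:corrector}
For $i=1,2$ there are conservative pairs $(g_i^k,J_i^k)_{k\ge1}$ such that
\[
 r_i^k:=a(\nabla x_i+\nabla g_i^k)-J_i^k\longrightarrow0\quad\text{in }\CL_1 .
\]
The matrices $(\la J_i^k,\nabla x_j\ra)_{ij}$ converge, and the symmetric part $A$ of their
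limit is positive definite.
\end{lemma}

\begin{proof}
For existence it is enough to show that the fields $a\nabla g-J$, with $(g,J)$ conservative,
are dense in $\CL_1$. Let $\zeta$ be orthogonal to all of them, and put
$\mathsf D=\nabla\nabla^\dagger$. This operator is bounded and non-negative, and it commutes
with the time shifts. The pairs $(0,J)$ with $\nabla^\dagger J=0$ show that
$\zeta\perp\ker\mathsf D$. For $\theta\in\Dom\partial\subset\CL_1$, the pair
$(\nabla^\dagger\theta,\partial\theta)$ is conservative. Hence
\[
 \la\zeta,a\mathsf D\theta\ra=\la\zeta,\partial\theta\ra .
\]
Take $\theta=(\mathsf D+s)^{-1}(1-t\partial^2)^{-1}\zeta$ with $s,t>0$. The operator
$\partial(\mathsf D+s)^{-1}(1-t\partial^2)^{-1}$ is bounded and skew-symmetric, so the right
side vanishes. As $t\to0$ and then $s\to0$, we have $\mathsf D\theta\to\zeta$. Thus
$\la\zeta,a\zeta\ra=0$ and $\zeta=0$.

Apply \eqref{eq:orth} to the difference of two of the pairs. This gives
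$\lambda\|\nabla g_i^k-\nabla g_i^l\|\le\|r_i^k-r_i^l\|$. So $\nabla g_i^k$ and $J_i^k$
converge.

Let $p\in\R^2$. Put $g=\sum p_ig_i^k$, $J=\sum p_iJ_i^k$ and
$\theta=\nabla(p\cdot x)+\nabla g$. By \eqref{eq:orth},
\[
 \la J,\nabla(p\cdot x)\ra=\la J,\theta\ra=\la a\theta,\theta\ra+o(1)
 \qquad(k\to\infty).
\]
It remains to bound $\|\theta\|$ from below. The functions $p\cdot x+\E g$ on $\eps\CH$
converge to $p\cdot z$ in $L^2_{\rm loc}$, because
$\int_Q(\E g)^2\le\rho^2\sum_{H\cap Q\neq\emptyset}\E g(H)^2\to0$. By \eqref{eq:erg}, their
energy in $Q$ is at most $|Q|\,\|\theta\|^2+o(1)$. Lemma~\ref{lem:compact} now gives
$\|\theta\|^2\ge c_*|p|^2$. Therefore $p\cdot Ap\ge\lambda c_*|p|^2$.
\end{proof}

\subsection{Averaging of Currents}

\begin{lemma}\label{lem:avg}
Let $J\in\CL_1$. Almost surely, for every continuous $\zeta$ supported in the interior of $Q$
and every $M$, the following holds uniformly over random functions $u$ with
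$\E\big[\CE_K(u)+\int_Ku^2\big]\le M$:
\[
 \E\sum_{z_e\in Q}d(e)^2\,\ol u(e)^2\le C,\qquad
 \E\sum_e\ol u\,\ol\zeta\,J\,\nabla x_j-\la J,\nabla x_j\ra\int\zeta\,\E u
 \longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Let $P_\ell$ denote averaging over the squares of the dyadic grid of side $\ell$. By
\eqref{eq:frost}, the measure which gives mass $d(e)^2$ to each of $(e_-,z_e)$ and
$(e_+,z_e)$, for $z_e\in Q$, is tame in the sense of Appendix~\ref{app:poincare}, with
exponent $1$. So is Lebesgue measure on $Q$. Lemma~\ref{lem:trace} gives the first claim. By
Cauchy--Schwarz and \eqref{eq:erg}, it also lets us replace $\ol u(e)$ by $P_\ell u(z_e)$ in
the sum, and $u$ by $P_\ell u$ in the integral, at a cost of $O(\ell^{1/4})$.

Fix $\ell$. The sum has become $\sum_S\E[u_SY_S]$ over finitely many grid squares, where
\[
 Y_S=\sum_{z_e\in S}\ol\zeta\,J\,\nabla x_j
\]
and each $z_e$ is assigned to one square. The variables $u_S$ are bounded in $L^2(\E)$, and
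$\E Y_S\to\la J,\nabla x_j\ra\int_S\zeta$ by \eqref{eq:erg}. So it suffices to show that the
variance of $Y_S$ under $\E$ tends to zero.

Let $J_k(e)$ be the conditional expectation of $J(e)$ given $\CH$ and the Brownian motions
within graph distance $k$ of $e$, truncated at $\pm kd(e)$. Then $J_k\to J$ in $\CL_1$. By
\eqref{eq:frost} and \eqref{eq:erg}, replacing $J$ by $J_k$ changes $Y_S$ in $L^2(\E)$ by at
most $C\|J-J_k\|+o(1)$. After this replacement the term of $e$ is at most $Ckd(e)^2$. Two
terms are independent once $|z_e-z_{e'}|>Ck\rho$. Two applications of \eqref{eq:frost} bound
the variance by $Ck^3\rho$, which tends to zero.
\end{proof}

\section{Harmonicity of the Mean}\label{sec:mean}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
By a partition of unity, we may assume that $\psi$ is supported in the interior of a rational
square $Q$ and that $K=12Q$. Let $(G,f)$ be $(K,M)$-admissible for $\eps\CH$, and let
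$u=\phi^{G,f}-\phi^G$. By \eqref{eq:adm} and \eqref{eq:energy},
\begin{equation}\label{eq:apriori}
 \E\Big[\CE(u)+\int_Ku^2\Big]\le C .
\end{equation}
Every error term below is uniform in $(G,f)$.

Fix $k$ in Lemma~\ref{lem:corrector} and drop it from the notation. Write $\psi_i$ and
$\psi_{ij}$ for the partial derivatives of $\psi$, sum over repeated indices, and put
$\theta_i=\nabla x_i+\nabla g_i$. We test \eqref{eq:lin} against
\[
 v=\psi+g_i\psi_i ,
\]
which is set to zero on vertices other than the cells meeting $K$.

We start with the time derivative. By stationarity, $\E\partial u=0$ and
$\E[g_i\,\partial u]=-\E[u\,\partial g_i]$ at each cell. Since
$\deg\cdot\,\partial g_i=\nabla^*J_i$, we obtain
\[
 \E\sum\deg\cdot\,v\,\partial u=-\E\sum_e\nabla(u\psi_i)\,J_i .
\]
Therefore
\begin{equation}\label{eq:test}
 \E\la f,v\ra=\E\sum_e\big[b\,\nabla u\,\nabla v-\nabla(u\psi_i)\,J_i\big].
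\end{equation}
Only edges with $z_e\in Q$ contribute. The product rule and Taylor's formula give
\begin{align*}
 \nabla v&=\ol{\psi_i}\,\theta_i+O\big(d(e)^2+d(e)(|\ol{g_1}|+|\ol{g_2}|)\big),\\
 \nabla(u\psi_i)&=\ol{\psi_i}\,\nabla u+\ol u\,\ol{\psi_{ij}}\,\nabla x_j
 +O\big(d(e)^2|\ol u|\big).
\end{align*}
Each remainder contains a spare factor $d(e)\le2\rho$. By Cauchy--Schwarz,
\eqref{eq:frost}, \eqref{eq:erg}, \eqref{eq:apriori} and the first claim of
Lemma~\ref{lem:avg}, the remainders contribute $O(\rho)$ to \eqref{eq:test}. The first
condition in \eqref{eq:adm} gives
\[
 \E|\la f,g_i\psi_i\ra|\le C\sum_{H\cap Q\neq\emptyset}|H|\,\E(|g_1(H)|+|g_2(H)|)=O(\rho).
\]
Since $b\theta_i-J_i=(b-a)\theta_i+r_i$, we conclude that
\[
 \la f,\psi\ra
 =\E\sum_e\ol{\psi_i}\,\nabla u\,\big[(b-a)\theta_i+r_i\big]
 -\E\sum_e\ol u\,\ol{\psi_{ij}}\,J_i\,\nabla x_j+o(1).
\]
By Lemma~\ref{lem:env}, \eqref{eq:erg} and \eqref{eq:apriori}, the first sum is at most
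$C(\|r_1\|+\|r_2\|)+o(1)$ in absolute value, where $C$ does not depend on $k$. By
Lemma~\ref{lem:avg} and \eqref{eq:energy}, the second sum is
$\la J_i,\nabla x_j\ra\int\psi_{ij}\,m_{G,f}+o(1)$. Let $\eps\to0$, and then $k\to\infty$.
\end{proof}

\section{The Central Limit Theorem}\label{sec:clt}

\subsection{A Deterministic Criterion}

Let $D$ be a bounded domain, and let $(\CH_n)$ be regular and $A$-homogenizing on $D$. Let
$G_n$ be Dirichlet graphs such that, for each compact subset of $D$ and all large $n$, $G_n$
extends $\CH_n$ over that subset. The boundary enters only through the following condition.
\begin{enumerate}
\item[(B)] Every sequence of functions $v_n$ on $G_n$ with bounded energy is bounded in
$L^2_{\rm loc}(D)$, and all of its limit points lie in $H_0^1(D)$.
\end{enumerate}

\begin{proposition}\label{prop:clt}
Assume {\rm(B)}. Let $\phi_n$ have law $\mu_{G_n}$ and let $\Phi$ be the $A$-GFF on $D$. Then
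$\phi_n\to\Phi$ in law in $H^{-s}_{\rm loc}(D)$ for all $s>0$. Suppose moreover that $\nu_n$
are signed measures on pairs $(H,z)$, that $(|\nu_n|)$ is tame on a compact subset of $D$, and
that the $z$-marginals of $\nu_n$ converge weakly to $\nu$. Then
$\int\phi_n(H)\,d\nu_n\to\la\Phi,\nu\ra$ in law, jointly for any finite number of such
sequences.
\end{proposition}

\begin{proof}
Let $F$ be bounded with compact support in $D$, and put $f_n(H)=\int_HF$. Fix $t\in\R$. By
(B), for each compact $K\subset D$, the pairs $(G_n,tf_n)$ are eventually $(K,M)$-admissible
for some $M$. By \eqref{eq:energy}, the means $m_{G_n,tf_n}$ have energy at most $Ct^2$. By
(B) and Lemma~\ref{lem:compact}, they are precompact in $L^2_{\rm loc}(D)$, with limit points
$m\in H_0^1(D)$. The homogenizing property says that $-\nabla\cdot A\nabla m=tF$, which
identifies $m$. Hence
\[
 \frac d{dt}\log\E e^{t\int F\phi_n}=\int F\,m_{G_n,tf_n}\longrightarrow
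 t\int F\,(-\nabla\cdot A\nabla)^{-1}F .
\]
The left side is $O(|t|)$ uniformly in $n$, so we may integrate in $t$. The Laplace transforms
converge, and so $\int F\phi_n\to\la\Phi,F\ra$ in law. Joint convergence follows by linearity.

We turn to tightness. Let $K\subset D$ be a finite union of dyadic squares. By
Lemma~\ref{lem:poincare}(i) and \eqref{eq:bl}, for every $\delta>0$ and all small dyadic
$\ell$,
\[
 \E\|(P_{\ell/2}-P_\ell)\phi_n\|_{L^2(K)}^2\le C_\delta\ell^{-2\delta}.
\]
A function with mean zero on each grid square of side $\ell$ has $H^{-s}$ norm at most
$C\ell^s$ times its $L^2$ norm, for $0<s\le1$. Take $\delta<s$ and sum over $\ell$. This gives
$\sup_n\E\|\one_K\phi_n\|_{H^{-s}}<\infty$ for every $s>0$, and tightness follows by compact
embedding.

For the last claim, pass to a subsequence along which the marginals of $|\nu_n|$ converge.
Translate the grids so that the limit does not charge their lines. Let $\alpha$ be the
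exponent of tameness. By Lemma~\ref{lem:trace} and \eqref{eq:bl},
\[
 \E\Big(\int\big(\phi_n(H)-P_\ell\phi_n(z)\big)\,d\nu_n\Big)^2\le C\ell^{\alpha/2}.
\]
For fixed $\ell$, the variable $\int P_\ell\phi_n\,d\nu_n$ converges in law to
$\la\Phi,P_\ell\nu\ra$, where $P_\ell\nu$ has density $\nu(S)/|S|$ on each grid square $S$.
Finally, $|\nu|(S)\le C\ell^\alpha$ for all squares of side $\ell$. The telescoping argument of
Lemma~\ref{lem:trace}, with the usual Poincar\'e inequality, shows that $P_\ell\nu\to\nu$ in
$H^{-1}(D)$. Let $\ell\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
In view of Theorem~\ref{thm:mean}, only (B) needs to be checked. Extend $v_n$ by zero to all
cells. By Lemma~\ref{lem:compact} with $U=\C$, the sequence is precompact in $L^2$. Its limit
points lie in $H^1(\C)$ and vanish outside $\ol D$. Since $D$ is Lipschitz, they lie in
$H_0^1(D)$.
\end{proof}

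\subsection{Quantum Cones}

In this subsection $\eta$ is a whole-plane space-filling $\mathrm{SLE}_{16/\gamma^2}$ from
$\infty$ to $\infty$. It is sampled independently of the field $h$ and then parameterized by
$\mu_h$, with $\eta(0)=0$. Whether two segments of $\eta$ are adjacent depends only on the
unparameterized curve.

Put $Q_\gamma=2/\gamma+\gamma/2$. For $\alpha\in\{0,\gamma\}$, let $h^\alpha$ be the
$\alpha$-quantum cone in the circle average embedding \cite[Definition~4.10]{DMS21}. On $B_1$
it is $h^{\rm GFF}-\alpha\log|\cdot|$, where $h^{\rm GFF}$ is the whole-plane GFF with average
zero on $\partial B_1$. Outside $B_1$ only the radial part is changed: the process
$s\mapsto h^\alpha_{e^s}(0)+Q_\gamma s$ is a Brownian motion with drift $Q_\gamma-\alpha$,
conditioned to stay positive. In particular, the laws of $h^0$ and $h^\gamma$ are equivalent on
each annulus centered at $0$.

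Let $\CH^{\gamma,\eps}$ consist of the cells $\eta([x-\eps,x])$, $x\in\eps\Z$, for the field
$h^\gamma$. This is the whole-plane mated-CRT map. Let $\CH^{0,\eps}$ be defined in the same way
from $h^0$, with $x\in\eps(\Z+\vartheta)$ for an independent uniform $\vartheta\in[0,1]$. By the
scale invariance of the cone \cite[Proposition~4.13]{DMS21},
\begin{equation}\label{eq:scale}
 \CH^{0,\eps}\overset{d}{=}R_\eps^{-1}\CH^{0,1},
\end{equation}
for random factors $R_\eps$ which tend to $\infty$ almost surely as $\eps\to0$.

The configuration $\CH^{0,1}$ satisfies (A1) and (A2) by \cite[Proposition~3.1]{GMS21}. It
satisfies (A3) and (A4) by Lemma~\ref{lem:cone}. Its law is rotation invariant, and
Theorem~\ref{thm:general} determines $A$ from this law. Hence $A=\beta I$ for some
$\beta=\beta(\gamma,V)>0$.

\begin{lemma}\label{lem:transfer}
Let $K\subset\C\setminus\{0\}$ be compact. Let $\mathcal A_\eps$ be events determined by the
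cells meeting $K$, their neighbors, and the edges between these. If
$\PP(\CH^{0,\eps}\in\mathcal A_\eps)\to0$, then $\PP(\CH^{\gamma,\eps}\in\mathcal A_\eps)\to0$.
\end{lemma}

\begin{proof}
Condition on the unparameterized curve, and let $\hat\eta$ be its parameterization by Lebesgue
measure with $\hat\eta(0)=0$. The origin is almost surely visited only once. Choose $0<s<T$ so
that $\hat\eta([-s,s])\subset B_{1/2}$ and so that all visits to some neighborhood of $K$ occur
at times $s<|t|<T$. The set $X=\hat\eta([-T,-s]\cup[s,T])$ lies in an annulus about $0$. Put
\[
 m_+=\mu_h(\hat\eta([0,s])),\qquad m_-=\mu_h(\hat\eta([-s,0])).
\]
For small $\eps$, the relevant cells are subsegments of the two parts of $X$. They are then
determined by $\mu_h|_X$ and by the two offsets $m_\pm/\eps$ modulo $1$. For the $0$-cone these
offsets are shifted by $\vartheta$.

Choose smooth bump functions $f_\pm\ge0$ of unit Dirichlet norm, supported away from $0$ and in
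the interiors of $\hat\eta([0,s])$ and $\hat\eta([-s,0])$. Their supports are disjoint from each
other and from $X$. For either cone, $h=h^\perp+Z_+f_++Z_-f_-$, where $Z_\pm$ are independent
standard Gaussians which are independent of $h^\perp$. The field $h^\perp$ determines
$\mu_h|_X$. Given $h^\perp$, the mass $m_\pm$ is a smooth function of $Z_\pm$ with positive
derivative. So $(m_+,m_-)$ has a conditional density, and the offsets converge in total
variation to independent uniform variables.

Up to an error which tends to zero, we may therefore take the offsets uniform and independent of
$\mu_h|_X$, for both cones. The law of $\mu_h|_X$ under $h^\gamma$ is absolutely continuous with
respect to its law under $h^0$, and these laws do not depend on $\eps$. The lemma follows.
\end{proof}

By \eqref{eq:scale} and Theorem~\ref{thm:mean}, the properties (R1) and (R2) and the convergence
$\Delta\to0$ hold in probability for $\CH^{0,\eps}$, with deterministic constants. By
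Lemma~\ref{lem:transfer}, they hold in probability for $\CH^{\gamma,\eps}$ on compact subsets of
$\C\setminus\{0\}$. Countably many conditions suffice to express them. Indeed, $\Delta$ is
subadditive in $\psi$, and it is at most $C\|\psi\|_{C^2}$ by \eqref{eq:adm} and
\eqref{eq:energy}. A diagonal argument now gives the following.

\begin{proposition}\label{prop:plane}
Every sequence $\eps\to0$ has a subsequence along which, almost surely, $(\CH^{\gamma,\eps})$
satisfies {\rm(R1)} and {\rm(R2)} and is $\beta I$-homogenizing on $\C\setminus\{0\}$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:disk}}

We return to the disk, and use three known facts.
\begin{enumerate}
\item[(M1)] Two times have the same image under $\eta$ exactly when they are linked by a finite
chain of identifications. For $0<a<1/2$, the law of the increments of $(L,R)$ on $[a,1-a]$ is
absolutely continuous with respect to the corresponding law for the $\gamma$-quantum cone. In
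both settings, the curve-decorated quantum surface parameterized by $\eta([a,1-a])$ is the same
measurable function of these increments. See \cite[Theorems~1.9 and~1.11]{DMS21} and
\cite[Theorem~1.1 and its proof]{AG21}.
\item[(M2)] Consider the random walk on the cells of $\CG_n$, stopped at the boundary. Its
conditional law converges in probability to the law of Brownian motion stopped at $\partial\D$,
modulo time parameterization and uniformly in the starting point \cite[Theorem~3.4]{GMS21}.
\item[(M3)] $\max_x|\Psi_n(x)-\eta(x)|\to0$ in probability \cite[Section~3.4]{GMS21}.
\end{enumerate}

It suffices to show that every sequence of integers has a subsequence along which the
conclusions hold almost surely. Choose it so that Proposition~\ref{prop:plane} applies with
$\eps=1/n$, and so that (M2) and (M3) hold almost surely.

\medskip\noindent\emph{Step 1: the interior.}
By (M1), the cells containing a given point span a connected subgraph. The same is then true of
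the cells meeting any connected compact set. Otherwise these cells would split into two
non-adjacent families, whose unions would have to share a point of the set. In particular (R3)
holds.

The properties (R1), (R2) and $\beta I$-homogenizing are local and conformally invariant. To see
this, note that a conformal map is bi-Lipschitz on compact sets, which only changes $N$ and $M$.
It changes $w$ by a factor $1+o(1)$, it moves centroids relative to their cells by $o(1)$, and it
preserves the integral of $m$ against the Laplacian of $\psi$. The existence of a local bound
\begin{equation}\label{eq:holder}
 \mu_h(B_r(z))\le Cr^\alpha\qquad\text{for some }\alpha>0
\end{equation}
is also conformally invariant. It holds for the cone away from $0$, by \eqref{eq:gmc}.

By Proposition~\ref{prop:plane} and (M1), all of these properties hold almost surely in the
interior of $\eta([a,1-a])\subset\ol\D$, for each rational $a$. Since
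$\eta(0)=\eta(1)\in\partial\D$, these interiors exhaust $\D$. Thus the cells of $\CG_n$ are
regular and $\beta I$-homogenizing on $\D$. Boundary vertices have cells which touch
$\partial\D$, so $\CG_n$ eventually extends its cell configuration over any compact subset of
$\D$.

\medskip\noindent\emph{Step 2: the boundary.}
We verify (B). This condition does not depend on how double edges are counted. Let
$F\in C_c^\infty(\D)$ be non-zero, put $f_n(H)=\int_HF$, and let $u_n$ be the function on $\CG_n$
which solves $\nabla^*\nabla u_n=f_n$ at the interior vertices. Choose $r<r'<1$ with
$\supp F\subset B_r$, and put
\[
 N_n=\|u_n\|_{L^2(B_{r'})}+\CE(u_n)^{1/2}.
\]
The cells meeting a circle $\partial B_t$ span a connected subgraph. So the oscillation of $u_n$
on these cells, integrated over $t\in[r,r']$, is at most
$\sum_{E(\ol B_{r'})}d(e)|\nabla u_n(e)|\le CN_n$. Hence there is a $t\in[r,r']$ such that
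$|u_n|\le CN_n$ on all cells meeting $\partial B_t$. The function $u_n$ is discrete harmonic at
interior cells which do not meet $\supp F$. Optional stopping and (M2) give
\begin{equation}\label{eq:bdry}
 \limsup_n\ \operatorname*{ess\,sup}_{|z|\ge s}\frac{|u_n(z)|}{N_n}
 \le C\,\frac{\log s}{\log r'},\qquad r'<s<1 .
\end{equation}

We also have $\CE(u_n)=\int Fu_n\le CN_n$. Suppose that $N_n\to\infty$ along a subsequence. Then
$u_n/N_n$ has vanishing energy, so by Lemma~\ref{lem:compact} it has a non-zero constant as a
limit point. This contradicts \eqref{eq:bdry}. Thus $N_n$ is bounded.

By Lemma~\ref{lem:compact} and \eqref{eq:bdry}, each limit point $u$ of $(u_n)$ has finite
Dirichlet energy and tends to zero at $\partial\D$. So $u\in H_0^1(\D)$. Along the corresponding
subsequence,
\[
 c_*\|\nabla u\|_{L^2}^2\le\lim\CE(u_n)=\int Fu\le\|F\|_{H^{-1}}\|\nabla u\|_{L^2}.
\]
Since $\|f_n\|_{\CG_n}^2=\CE(u_n)$, it follows that
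$\limsup\|f_n\|_{\CG_n}\le c_*^{-1/2}\|F\|_{H^{-1}}$.

Now suppose that $\CE(v_n)\le1$. Then $\limsup|\int Fv_n|\le c_*^{-1/2}\|F\|_{H^{-1}}$ for every
$F\in C_c^\infty(\D)$. Taking one $F$ with $\int F\neq0$ and using Lemma~\ref{lem:compact}, we see
that $(v_n)$ is bounded in $L^2_{\rm loc}(\D)$. Each limit point is a bounded functional on
$H^{-1}(\D)$, so it lies in $H_0^1(\D)$. This proves (B).

\medskip\noindent\emph{Step 3: conclusion.}
Proposition~\ref{prop:clt} now gives the convergence in $H^{-s}_{\rm loc}(\D)$. For
$F\in C_c(\D)$, let $\nu_n$ give mass $n^{-1}F(\Psi_n(x))$ to the pair
$(\eta([x-1/n,x]),\eta(x))$. By (M3), these measures eventually live on a fixed compact set
$K\subset\D$, and their marginals converge to $F\mu_h$. Each cell has $\mu_h$-mass $1/n$. So for
small squares $S$ of side at least $\rho_n(K)$,
\[
 |\nu_n|(z\in S)\le\|F\|_\infty\,\mu_h(3S).
\]
By \eqref{eq:holder}, $(|\nu_n|)$ is tame, and the last part of Proposition~\ref{prop:clt}
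finishes the proof. \qed

\appendix

\section{Functions on Cells}\label{app:poincare}

Let $(\CH_n)$ be regular on $U$. Let $K'\subset U$ be compact, let $K$ be a compact subset of its
interior, and put $\rho=\rho_n(K')$. We take $n$ large. Constants do not depend on $n$ or on the
function $u$.

\begin{lemma}\label{lem:poincare}
Let $\delta>0$ and let $S\subset K'$ be a square of side $\ell$.
\begin{enumerate}
\item[\rm(i)] $|S|^{-1}\int_S|u-u_S|\le C_\delta\ell^{-\delta}\CE_S(u)^{1/2}$. If $S$ is fixed and
$n$ is large enough, then $C_\delta\ell^{-\delta}$ can be replaced by a constant depending only on
$C_1$.
\item[\rm(ii)] If $\ell\ge\rho$ and $3S\subset K'$, then
$|u(H)-u_S|\le C_\delta\rho^{-\delta}\CE_{3S}(u)^{1/2}$ for each cell $H$ meeting $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (R3), the oscillation of $u$ on a horizontal or vertical chord of $S$ is at most the sum of
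$|\nabla u(e)|$ over the edges whose two endpoints meet the chord. For a given $e$, the positions
of such chords have measure at most $\ell_e=\min\{\ell,d(e_-),d(e_+)\}$. Join two uniform points of
$S$ by one horizontal and one vertical segment. This gives
\[
 \frac1{|S|}\int_S|u-u_S|\le\frac2\ell\sum_{E(S)}\ell_e|\nabla u(e)|
 \le2\Big(\sum_{H\cap S\ne\emptyset}\deg(H)\frac{\min\{\ell,d(H)\}^2}{\ell^2}\Big)^{1/2}
 \CE_S(u)^{1/2}.
\]
If $\ell\ge\rho$, the sum in parentheses is at most $\ell^{-2}\int_{3S}w$. This proves the second
claim of (i).

In general, group the cells by the least $j\ge0$ with $d(H)\le2^j\ell$. The $j$th group lies in
$2^{j+2}S$, and also in a fixed compact set $K''\subset U$. By H\"older's inequality and (R2), it
contributes at most
\[
 C(2^j\ell)^{-2}\int_{K''\cap2^{j+2}S}w\le C(2^j\ell)^{-2/p}.
\]
Sum over $j$ and take $p\geq1/\delta$. This proves (i).

For (ii), note that $w(H)^p|H|\le C$ and $|H|\ge d(H)^2/w(H)$. With (R1), this gives
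$w(H)^{p-1}\le C\rho^{-2N}$ for every $p$. So $w(H)\le C_\delta\rho^{-\delta}$ for every
$\delta>0$. Choose a square $S_0$ of side $d(H)$ with $H\subset S_0\subset3S$. Then
\[
 |u(H)-u_{S_0}|\le w(H)\,\frac1{|S_0|}\int_{S_0}|u-u_{S_0}| .
\]
Join $S_0$ to $3S$ by $O(\log(1/\rho))$ nested squares whose consecutive sides have ratio at most
$2$. All of these sides are at least $\rho^N$. Apply (i) to each square, and once more to compare
$u_{3S}$ with $u_S$. Since $\delta$ is arbitrary, (ii) follows.
\end{proof}

Let $\nu_n$ be measures on pairs $(H,z)$ with $H\in\CH_n$ and $z\in H\cap K$. We call $(\nu_n)$
\emph{tame} on $K$, with exponent $\alpha>0$, if $\nu_n(z\in S)\le C\ell^\alpha$ for all squares
$S$ of side $\ell\ge\rho_n(K)$. Lebesgue measure is regarded as a measure on the pairs $(H_z,z)$.
Recall that $P_\ell$ averages over the squares of a dyadic grid.

\begin{lemma}\label{lem:trace}
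Let $(\nu_n)$ be tame on $K$ with exponent $\alpha$. There is an $\ell_0>0$ such that, for dyadic
$\ell\in[\rho,\ell_0]$,
\[
 \int|u(H)-P_\ell u(z)|^2\,d\nu_n\le C\ell^{\alpha/2}\CE_{K'}(u).
\]
\end{lemma}

\begin{proof}
Take $\ell_0$ so small that $3S\subset K'$ for each grid square $S$ which meets $K$. When
$\ell\ge\rho$, an edge belongs to $E(3S)$ for a bounded number of grid squares $S$ of side $\ell$.
By Lemma~\ref{lem:poincare}(i) with $\delta=\alpha/4$,
\[
 \int|P_{\ell/2}u-P_\ell u|^2\,d\nu_n\le C\sum_S\ell^{\alpha}\ell^{-\alpha/2}\CE_S(u)
 \le C\ell^{\alpha/2}\CE_{K'}(u).
\]
At the dyadic scale $\ell\in[\rho,2\rho)$, Lemma~\ref{lem:poincare}(ii) gives the same bound for
$u(H)-P_\ell u(z)$. Sum the square roots over the scales.
\end{proof}

\begin{lemma}\label{lem:compact}
Suppose that $\CE_K(u_n)$ is bounded for each compact $K\subset U$. Suppose also that $\int Fu_n$ is
bounded for one bounded, compactly supported $F$ with $\int F\ne0$. Then $(u_n)$ is precompact in
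$L^2_{\rm loc}(U)$. If $u_n\to u$, then for each open $O\subset U$,
\[
 c_*\int_O|\nabla u|^2\le\liminf_n\CE_O(u_n),
\]
where $c_*>0$ depends only on $C_1$.
\end{lemma}

\begin{proof}
Let $S$ and $S'$ be neighboring grid squares of a fixed side $\ell$. For large $n$, the second claim
of Lemma~\ref{lem:poincare}(i), applied to $3S$, gives
\begin{equation}\label{eq:nbr}
 |(u_n)_S-(u_n)_{S'}|^2\le C\,\CE_{3S}(u_n),
\end{equation}
with $C$ depending only on $C_1$. Since $U$ is connected, \eqref{eq:nbr} and Lemma~\ref{lem:trace}
bound $u_n$ in $L^2_{\rm loc}$ modulo constants. The assumption on $F$ bounds the constants. On a
compact set $P_\ell$ has finite rank, so Lemma~\ref{lem:trace} gives precompactness.

Finally, sum \eqref{eq:nbr} over the grid squares in a compact subset of $O$, and let $n\to\infty$.
This bounds the difference quotients of $P_\ell u$ in $L^2$ by $C\liminf\CE_O(u_n)^{1/2}$,
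uniformly in $\ell$. Let $\ell\to0$ and exhaust $O$.
\end{proof}

\section{The Ergodic Theorem}\label{app:erg}

\begin{proof}[Proof of Lemma~\ref{lem:erg}]
We may assume that $F\ge0$. Let $(S_k)$ be the squares containing the origin in a uniform dyadic
system independent of $\CH$. They are nested, $S_k$ has side $2^{k+s}$ with $s$ uniform on $[0,1]$,
and given $s$ the origin is uniform in $S_k$. The ergodic theorem of \cite[Section~2]{GMS22} states
that, under (A1), the average of $z\mapsto F(\CH-z)$ over $S_k$ tends almost surely to $\EE F$.

Call a square $S$ \emph{central} if $0\in\frac12S$, and let $\delta>0$. With probability at least
$c(\delta)>0$, a given central square $S$ lies in some $S_k$ of area at most $(1+\delta)|S|$.
With probability at least $c(\delta)$, it contains some $S_k$ of area at least $(1-\delta)|S|$.
Condition on $\CH$ and use $F\ge0$. We see that, almost surely, the averages over central squares
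tend to $\EE F$, uniformly as the side tends to infinity.

Let $F_j(\CH)$ be the indicator that there is a central square of side at least $jd(H_0)$ on which
the average differs from $\EE F$ by more than $\delta$. Then $F_j$ is invariant under dilations, and
$\EE F_j\to0$.

Fix a square $S$ and a central square $S'\supset S$. Suppose that the average of $F(\eps\CH-z)$ over
$S$ differs from $\EE F$ by more than $\delta$, for arbitrarily small $\eps$. By (A4), for each $j$
and all small such $\eps$, we have $F_j(\eps\CH-z)=1$ for almost every $z\in\frac12S$. The average
of $F_j(\eps\CH-z)$ over $S'$ is then at least $|S|/(4|S'|)$. But this average tends to $\EE F_j$,
by the previous step. For large $j$ this is a contradiction.
\end{proof}

\section{Space-Filling SLE Cells}\label{app:sle}

Let $h=h^{\rm GFF}$. For $q<4/\gamma^2$ and $z\in B_4$, we have
$\EE\mu_h(B_r(z))^q\le C_qr^{(2+\gamma^2/2)q-\gamma^2q^2/2}$ \cite[Section~2]{RV14}. Take $q=-1$ and
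$q$ slightly larger than $1$, and use a union bound over grids and dyadic radii. We obtain constants
$\alpha,\alpha',c>0$ such that, with probability $1-O(r_0^c)$,
\begin{equation}\label{eq:gmc}
 r^{\alpha'}\le\mu_h(B_r(z))\le r^\alpha\qquad\text{for all }r\le r_0\text{ and }z\in B_3 .
\end{equation}
We also use \cite[Proposition~3.4 and Remark~3.9]{GHM20}. For each $\iota>0$, outside an event whose
probability decays faster than any power of $r_0$,
\begin{equation}\label{eq:ball}
 \text{each segment of $\eta$ in $B_3$ of diameter $d\le r_0$ contains a disk of radius }
 d^{1+\iota}.
\end{equation}
A longer segment has subsegments of each smaller diameter. Combining \eqref{eq:gmc} and
\eqref{eq:ball}, we find constants $c,C>0$ such that, with probability $1-O(\eps^c)$,
\begin{equation}\label{eq:size}
 \text{each segment of $\eta$ meeting $B_2$, of mass $m\le\eps$, has diameter in }[m^C,m^c].
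\end{equation}

The bound on the degree below is stronger than the finite range of moments obtained in
\cite[Section~4]{GMS21}. It comes from comparing the two cones at a point sampled from $\mu_h$, a
device which is also used in \cite{Hol26}.

\begin{lemma}\label{lem:cone}
The configuration $\CH^{0,1}$ satisfies {\rm(A3)} and {\rm(A4)}. Moreover, $\deg(H_0)$ has an
exponential tail.
\end{lemma}

\begin{proof}
\emph{Range of sizes.} We can couple the fields so that $h^0-h^{\rm GFF}$ is a radial function which
vanishes on $B_1$. By the law of large numbers for the two radial processes, it is $o(\log R)$ on
$B_{3R}$. For $R=2^k$, the field $h'=h^{\rm GFF}(R\,\cdot)-h^{\rm GFF}_R(0)$ has the law of
$h^{\rm GFF}$. Almost surely, uniformly over $X\subset B_3$,
\[
 \mu_{h^0}(RX)=R^{2+\gamma^2/2+o(1)}\mu_{h'}(X).
\]
Apply \eqref{eq:size} to $h'$ and $\eta/R$ with $\eps=1/R$, and use the Borel--Cantelli lemma. For
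large $k$, a unit mass cell which meets $B_R$ has no subsegment in $B_{3R}$ of diameter greater than
$R^{1-c}$. So it lies in $B_{3R}$, and its diameter is between $R^{1-5C}$ and $R^{1-c}$. This gives
(A4).

\emph{Shape.} By \eqref{eq:scale}, the law of $(d(H_0)^2/|H_0|,\deg(H_0))$ in $\CH^{0,\eps}$ does not
depend on $\eps$. On $B_1$ we have $h^0=h^{\rm GFF}$. By \eqref{eq:size}, with probability
$1-O(\eps^c)$, the cell $H_0$ and its neighbors lie in $B_{1/2}$ and
$\eps^C\le d(H_0)\le\eps^c$. By \eqref{eq:ball}, for each $\iota>0$,
\[
 \PP\big(d(H_0)^2/|H_0|>\eps^{-2C\iota}\big)=O(\eps^c).
\]
Since $\iota$ is arbitrary, $d(H_0)^2/|H_0|$ has all moments. This is also shown in
\cite[Theorem~4.1]{GMS21}.

\emph{Degree.} Let $\mathcal B(z,h)$ be the following event. There are segments $I_0,\dots,I_n$ of
$\eta$ in $B_{1/2}$, with non-overlapping time intervals and each of $\mu_h$-mass $\eps$, such that
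$z\in I_0$ and $I_1,\dots,I_n$ are adjacent to $I_0$. If $H_0$ has at least $n$ neighbors and these
cells lie in $B_{1/2}$, then $\mathcal B(z,h)$ holds for all $z\in H_0$. This set has mass $\eps$. On
$B_1$ the covariance of $h=h^{\rm GFF}$ is $-\log|z-z'|$. The Cameron--Martin formula therefore gives
\begin{align*}
 \PP(H_0\text{ has at least $n$ neighbors})
 &\le C\eps^c+\eps^{-1}\,\EE\int_{B_{1/2}}\one_{\mathcal B(z,h)}\,d\mu_h(z)\\
 &=C\eps^c+\eps^{-1}\int_{B_{1/2}}\PP\big(\mathcal B(z,h-\gamma\log|\cdot-z|)\big)\,dz .
\end{align*}

On $B_1(z)\supset B_{1/2}$, the field $h-h_1(z)-\gamma\log|\cdot-z|$ is a $\gamma$-quantum cone
centered at $z$. For this cone, the segments $I_j$ have mass $\eps e^{-\gamma h_1(z)}$. The variable
$h_1(z)$ is Gaussian with bounded variance. So outside an event of probability $Ce^{-cn}$, this mass
lies in $[\eps',2\eps')$ for one of $O(\sqrt n)$ deterministic values $\eps'$.

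Consider the mated-CRT map of this cone with mesh $\eps'$. The time interval of $I_0$ contains $0$, so
it meets only the intervals of the six vertices nearest to $0$. Each $I_j$ meets the interval of a
vertex which is equal or adjacent to one of these six. The interval of a vertex meets at most three of
the $I_j$. Hence one of the six vertices has degree at least $n/18-1$. The degree of a given vertex of
the mated-CRT map has an exponential tail, and its law does not depend on the mesh
\cite[Lemma~2.2]{GMS19}. Altogether,
\[
 \PP(H_0\text{ has at least $n$ neighbors})\le C\eps^c+C\eps^{-1}\sqrt n\,e^{-cn}.
\]
Take $\eps=e^{-cn/2}$. Since edges have multiplicity at most two, $\deg(H_0)$ has an exponential tail.
With the bound on the shape, this gives (A3).
\end{proof}

\begin{thebibliography}{GMS22}

\bibitem[AG21]{AG21} M.~Ang and E.~Gwynne. Liouville quantum gravity surfaces with boundary as
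matings of trees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).

\bibitem[AW22]{AW22} S.~Armstrong and W.~Wu. $C^2$ regularity of the surface tension for the
$\nabla\phi$ interface model. \emph{Comm. Pure Appl. Math.} 75 (2022).

\bibitem[BG22]{BG22} N.~Berestycki and E.~Gwynne. Random walks on mated-CRT planar maps and
Liouville Brownian motion. \emph{Comm. Math. Phys.} 395 (2022).

\bibitem[BS11]{BS11} M.~Biskup and H.~Spohn. Scaling limit for a class of gradient fields with
nonconvex potentials. \emph{Ann. Probab.} 39 (2011).

\bibitem[BL76]{BL76} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and
Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an
application to the diffusion equation. \emph{J. Funct. Anal.} 22 (1976).

\bibitem[BCS26]{BCS26} S.~Buchholz, C.~Cotar and F.~Schweiger. Gradient Gibbs measures with
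non-convex potentials and the universality class of the Gaussian free field. arXiv:2608.14526.

\bibitem[DMS21]{DMS21} B.~Duplantier, J.~Miller and S.~Sheffield. Liouville quantum gravity as a
mating of trees. \emph{Ast\'erisque} 427 (2021). Numbering as in arXiv:1409.7055.

\bibitem[FS97]{FS97} T.~Funaki and H.~Spohn. Motion by mean curvature from the Ginzburg--Landau
$\nabla\phi$ interface model. \emph{Comm. Math. Phys.} 185 (1997).

\bibitem[GOS01]{GOS01} G.~Giacomin, S.~Olla and H.~Spohn. Equilibrium fluctuations for
$\nabla\varphi$ interface model. \emph{Ann. Probab.} 29 (2001).

\bibitem[GHM20]{GHM20} E.~Gwynne, N.~Holden and J.~Miller. An almost sure KPZ relation for SLE and
Brownian motion. \emph{Ann. Probab.} 48 (2020).

\bibitem[GHS23]{GHS23} E.~Gwynne, N.~Holden and X.~Sun. Mating of trees for random planar maps and
Liouville quantum gravity: a survey. \emph{Panor. Synth\`eses} 57 (2023).

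\bibitem[GMS19]{GMS19} E.~Gwynne, J.~Miller and S.~Sheffield. Harmonic functions on mated-CRT maps.
\emph{Electron. J. Probab.} 24 (2019).

\bibitem[GMS21]{GMS21} E.~Gwynne, J.~Miller and S.~Sheffield. The Tutte embedding of the mated-CRT
map converges to Liouville quantum gravity. \emph{Ann. Probab.} 49 (2021).

\bibitem[GMS22]{GMS22} E.~Gwynne, J.~Miller and S.~Sheffield. An invariance principle for ergodic
scale-free random environments. \emph{Acta Math.} 228 (2022).

\bibitem[Hol26]{Hol26} N.~Holden. The Tutte embedding of tree-weighted planar maps converges to
Liouville quantum gravity. arXiv:2610.10501.

\bibitem[HS23]{HS23} N.~Holden and X.~Sun. Convergence of uniform triangulations under the Cardy
embedding. \emph{Acta Math.} 230 (2023).

\bibitem[HY26]{HY26} N.~Holden and P.~Yu. The circle packing and Riemann uniformization embedding of
the tree-weighted planar maps converges to Liouville quantum gravity. arXiv:2610.10505.

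\bibitem[LOY98]{LOY98} C.~Landim, S.~Olla and H.-T. Yau. Convection--diffusion equation with
space--time ergodic random flow. \emph{Probab. Theory Related Fields} 112 (1998).

\bibitem[Mil11]{Mil11} J.~Miller. Fluctuations for the Ginzburg--Landau $\nabla\phi$ interface model
on a bounded domain. \emph{Comm. Math. Phys.} 308 (2011).

\bibitem[NS97]{NS97} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient
perturbations of a massless free field. \emph{Comm. Math. Phys.} 183 (1997).

\bibitem[RV14]{RV14} R.~Rhodes and V.~Vargas. Gaussian multiplicative chaos and applications: a
review. \emph{Probab. Surv.} 11 (2014).

\bibitem[Tar09]{Tar09} L.~Tartar. \emph{The General Theory of Homogenization}. Springer, 2009.

\end{thebibliography}

\end{document}
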